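\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}

\title{On Hyperbolic Links Detected by the Colored Jones Polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The colored Jones polynomial detects a link if no other link has the same polynomials in all colors. We show that it detects the Whitehead link, the Borromean rings, and infinitely many other hyperbolic links. The same therefore holds for finite type invariants. The main step is a criterion, in terms of degrees, for a component to bound a disc meeting the other components in prescribed numbers of points. We obtain it by splitting the $R$-matrix state sum into quantum modules of ideal tetrahedra, which are glued by edge relations alone. The criterion also decides whether the wrapping number of a knot in a solid torus equals its winding number.
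\end{abstract}
\maketitle

\section{Introduction}

For a link $L=K_0\cup\dots\cup K_\ell$ in $S^3$, the colored Jones polynomial is a function
\[
J_L\colon \mathbb{Z}_{>0}^{\ell+1}\rightarrow\mathbb{Z}[v^{\pm1/2}].
\]
The color $n$ is the $n$-dimensional representation $V_n$ of $U_v(\mathfrak{sl}_2)$, and each component has framing zero. The unknot has $J(n)=[n]$, where $\{a\}=v^a-v^{-a}$ and $[a]=\{a\}/\{1\}$. We write the colors as $(n,\bm)$, with $n$ on $K_0$. There are two ways of relating this function to surfaces bounded by $K_0$:
\begin{enumerate}
\item If $K_0$ is unknotted, the other components, colored by $\bm$, give an element $\sum_d c_d(\bm)V_{d+1}$ of the skein module of a solid torus, and
\begin{equation}\label{eq:annular}
J_L(n,\bm)=\sum_{d\ge0} c_d(\bm)\,[n(d+1)].
\end{equation}
The largest $d$ that occurs is the \emph{annular degree}. If $K_0$ bounds a disc meeting $K_j$ in $w_j$ points, this degree is at most $\sum_j w_j(m_j-1)$.
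\item A diagram of $L$ gives both a state sum for $J_L$ and an ideal triangulation. At $v=1$, the recursions of the summand become the gluing equations. This goes back to D.~Thurston; see \cite{Cho} and, for the work closest to ours, Detcherry and Garoufalidis \cite{DG}. The linearized gluing equations govern spun-normal surfaces.
\end{enumerate}

Hoste and Przytycki \cite{HP} conjectured that the bound in (1) is attained by some disc when all $m_j=2$. Ren recently found a counterexample \cite{Ren}. We use (2) to construct a disc from the degrees in varying colors, and apply it to the question of which links are determined by $J_L$, or by finite type invariants. The ordinary Jones polynomial already fails for unlinks \cite{EKT}. Link Floer homology detects the Whitehead link and the Borromean rings \cite{GLLM}, but to our knowledge no hyperbolic link was known to be detected by $J_L$ or by finite type invariants.

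\subsection{The construction of a spanning disc.}
Our local model appears in the description of the 3d quantum trace \cite{GY,PP} given by Chen and Kricker \cite{CK}. They show that corner-reduction turns the skein module of an ideal tetrahedron into a quantum torus modulo a lagrangian relation, and that the tetrahedra are then glued by edge relations only. We subdivide the $R$-matrix so that $J_L$ is assembled from the same local modules. We borrow this model but none of their theorems, and we prove the properties we need. There are three steps.
\begin{enumerate}
\item In a tensor product of quantum modules of tetrahedra, we find a relation whose leading term is a product of binomials attached to extremal collections of normal quadrilaterals (Proposition \ref{prop:relation}).
\item We split each crossing into five tetrahedra and find that summation over states imposes the edge relations. The constants in the vertex and edge relations play the role of the angles $\pi$ and $2\pi$, with one exceptional edge. The constant in each binomial is then computed by an Euler characteristic (Proposition \ref{prop:euler}).
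\item The relation becomes a recursion in $n$, with binomials chosen independently of $\bm$. One of them must vanish on the leading term of $J_L$. As $\bm$ varies, this controls both the Euler characteristic and the meridional boundary of a surface.
\end{enumerate}
Step (1) is inspired by the valuation methods of \cite{BS,BG} and by Kashiwara's bound on roots of $b$-functions \cite{Kash}. Step (3) is creative telescoping \cite{WZ}. That degrees of $J_L$ should record Euler characteristics was predicted by Kalfagianni and Tran \cite{KT}.

Let $\Bbbk=\bigcup_{D}\mathbb{Q}(v^{1/D})$. For an arbitrary link, write $\deg_L(\bm)=d$ if there is $F\in\Bbbk[t^{\pm1}]$, with highest power $t^{d+1}$, such that $J_L(n,\bm)=F(v^n)$ for all odd $n\ge1$. When $K_0$ is unknotted this is the annular degree. Call a subset of $\mathbb{Z}_{>0}^\ell$ \emph{large} if it is nonempty and is not contained in finitely many affine hyperplanes.

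\begin{thm}\label{thm:A}
Let $w_1,\dots,w_\ell$ be integers. Suppose that $\deg_L(\bm)=\sum_j w_j(m_j-1)$ for a large set of $\bm$. Then $K_0$ bounds an embedded disc meeting each $K_j$, $j\geq1$, transversely in exactly $w_j$ points.
\end{thm}

Our interest is in discs that do meet the link. The case $\ell=0$ recognizes the unknot and serves here as an intermediate step. (Detection of the unknot by finite type invariants is asserted in \cite{CC}, which we do not use.)

\subsection{The colored Jones polynomial decides whether wrapping equals winding.}
For the smallest intersection numbers allowed by homology, the criterion is also necessary.

\begin{thm}\label{thm:B}
The component $K_0$ bounds a disc meeting each $K_j$ in $|\lk(K_0,K_j)|$ points if and only if $\deg_L(\bm)=\sum_j|\lk(K_0,K_j)|(m_j-1)$ for all $\bm$.
\end{thm}

We do not claim that $J_L$ determines the wrapping number in general.

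\subsection{The colored Jones polynomial detects the Whitehead link and the Borromean rings.}
For a link $C$ with a chosen component and $f\in\mathbb{Z}$, let $B_f(C)$ be obtained by Bing doubling that component with framing $f$. Let $U$ be the unknot and $H$ the Hopf link. For $f\ne0$, the link $B_f(U)$ is a non-split two-bridge link of linking number zero, so it is hyperbolic \cite{Men}. The links $B_{\pm1}(U)$ are the two Whitehead links. The link $B_0(H)$ is the Borromean rings, and every $B_f(H)$ has the same hyperbolic complement.

\begin{thm}\label{thm:C}
Let $L$ be $B_f(U)$ with $f\neq0$, or $B_f(H)$ with $f\in\mathbb{Z}$. Every link $L'$ with $J_{L'}=J_L$ is isotopic to $L$ as an unoriented link. In particular, this holds if $L'$ and $L$ have the same finite type invariants.
\end{thm}

For the proof, Theorem \ref{thm:A} supplies two twice-punctured discs for $L'$. They must meet in two clasps, so $L'$ is a Bing double. A formula of Habiro recovers the invariants of the companion, which Theorem \ref{thm:A} then identifies.

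\section{Quantum modules of ideal tetrahedra}\label{sec:modules}

\subsection{The quantum module}
Consider $N$ ideal tetrahedra. In each one, give the three pairs of opposite edges the \emph{types} $0,+,-$. Let $W=\mathbb{R}^{2N}$ have coordinates $(\alpha_T,\eta_T)$. Omitting the subscript $T$, define the \emph{angles}
\[
\theta_0=1-2\alpha,\qquad\theta_+=\alpha-\eta,\qquad\theta_-=\alpha+\eta .
\]
They are measured in units of $\pi$ and sum to $1$. Write $\bar g$ for the linear part of an affine function $g$, and let $\Gamma$ be the lattice generated by all the $\bar\theta_{T,\square}$.

\begin{defn}
The quantum torus $\TT$ is spanned over $\Bbbk$ by monomials $X^g$, where $g=c+x\cdot\alpha+y\cdot\eta$, $c\in\mathbb{Q}$ and $\bar g\in\Gamma$, subject to
\[
X^c=v^c,\qquad X^gX^{g'}=v^{(x\cdot y'-x'\cdot y)/2}X^{g+g'}.
\]
In each tetrahedron, put
\[
(Z_0,Z_+,Z_-)=(X^{-\theta_0},X^{-\theta_+},-X^{-\theta_-}),\qquad
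(Y_0,Y_+,Y_-)=(Z_-^{-1},Z_0^{-1},Z_+^{-1}).
\]
Then $Z_\square Y_\square=v^2Y_\square Z_\square$. Let $I$ be the left ideal generated by all the \emph{lagrangian relations} $Z_\square+Y_\square-1$. We write $\equiv$ for equality in $\TT/I$.
\end{defn}

\begin{rem}
The $Z_\square$ correspond to the squares of the quantized shape parameters in \cite[\S3.1]{CK}, with $A^2=v^{-1}$ and the opposite multiplication; see also \cite{Dim}. The vertex relation is built into $\TT$.
\end{rem}

\subsection{Weights and quadrilaterals}
For $S\in W$ and $x\in\TT$, let $\wt_S(x)$ be the maximum of $\bar g(S)$ over the monomials $X^g$ of $x$.

\begin{defn}
Put $q_0=(0,-1)$ and $q_\pm=(\pm\frac12,\frac12)$. A point $S\in W$ is \emph{admissible} if its component in each tetrahedron $T$ is $s_Tq_{\square_T}$, for some type $\square_T$ and some $s_T\ge0$. It is \emph{integral} if every $s_T$ is an integer. An \emph{orthant} is the set of admissible points for one choice of the types $\square_T$.
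\end{defn}

The number $s_T$ will count normal quadrilaterals missing the edges of type $\square_T$. At $S$, the element $Z_{T,\square_T}$ has weight $0$ and $Y_{T,\square_T}$ has weight $-s_T$. For integral $S$, put
\[
g_S=-\sum_Ts_T\theta_{T,\square_T},\qquad Z^S=\prod_TZ_{T,\square_T}^{s_T}=\pm X^{g_S}.
\]
Checking the three types gives
\begin{equation}\label{eq:dual}
\bar g_S=2\bigl(\alpha(S)\cdot\eta-\eta(S)\cdot\alpha\bigr).
\end{equation}

\begin{lem}\label{lem:resonance}
Fix an orthant $O$, and let $\TT_O$ be the algebra generated by the corresponding elements $Z_T^{\pm1}$ and $Y_T$. Let $S\in O$ be integral, $x\in\TT_O$, and $a\ge0$. There is $x'\in\TT_O$ with
\[
\prod_{0\le k<a}(Z^S-v^{2k})\,x\equiv x',\qquad \wt_S(x')\le-a,\qquad \wt_{S'}(x')\le\wt_{S'}(x)\ \text{ for all }S'\in O.
\]
\end{lem}

\begin{proof}
By telescoping, $Z^S-1$ is a sum of terms $z(Z_T-1)$, where $z$ is a monomial in the $Z$'s and $s_T\ge1$. Such a term is congruent to $-zY_T$. If $x_0\in\TT_O$ is a monomial with $\wt_S(x_0)=-k$, then
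\[
(Z^S-v^{2k})x_0=v^{2k}x_0(Z^S-1).
\]
This is congruent to an element of $S$-weight at most $-k-1$, and no weight on $O$ has increased. On the other monomials, the factor $Z^S-v^{2k}$ increases no weight on $O$. Apply the factors in the order $k=0,1,\dots$.
\end{proof}

The lines $\bar\theta_\square=0$ cut the $(\alpha,\eta)$-plane into six closed sectors. Each sector has exactly one ray $\mathbb{R}_{\geq0}q_\square$ as a side. A \emph{chamber} of $W$ is a product of sectors; its admissible points form an orthant, which is a face of the chamber.

\begin{lem}\label{lem:sector}
For each chamber there is $G\equiv1$ whose weight is nonpositive on the chamber and negative at its non-admissible points.
\end{lem}

\begin{proof}
The two sectors adjacent to $q_0$ form the region $\eta\le-|\alpha|$. Take $G_T=Z_0+Y_0$ if $\alpha\le0$, and $G_T=Z_0^{-1}-Z_0^{-1}Y_0$ if $\alpha\ge0$. In both cases $G_T\equiv1$ and its weight is at most $-2|\alpha|$. The other sectors follow by cyclic symmetry. Put $G=\prod_TG_T$.
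\end{proof}

\subsection{Gluing of bounds}
Fix a norm on $W$. For a rational polyhedral cone $\sigma$ and $C\geq0$, let $\TT_\sigma(C)$ be spanned by the monomials with $\bar g(S)\le C|S|$ for all $S\in\sigma$.

An algebra generated over $\Bbbk$ by finitely many monomials is a quotient of a quantum affine space, hence noetherian. By Gordan's lemma this applies to $\TT_\sigma(0)$. The exponents in $\TT_\sigma(C)$ lie within a bounded distance of the polar cone of $\sigma$, so $\TT_\sigma(C)$ is a finitely generated left $\TT_\sigma(0)$-module.

Call a subset of $\TT$ \emph{$\sigma$-bounded} if it lies in $\TT_\sigma(C)+I$ for some $C$.

\begin{lem}\label{lem:patch}
Let a rational hyperplane cut $\sigma$ into $\sigma_+$ and $\sigma_-$. A subset which is $\sigma_+$-bounded and $\sigma_-$-bounded is $\sigma$-bounded.
\end{lem}

\begin{proof}
Let $C$ work for both halves, and put $\sigma_0=\sigma_+\cap\sigma_-$. Choose finitely many generators $\rho_i$ of the left $\TT_{\sigma_0}(0)$-module $I\cap\TT_{\sigma_0}(C)$. Choose $C'\ge C$ with all $\rho_i\in\TT_W(C')$.

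An element of the subset has representatives $x_\pm\in\TT_{\sigma_\pm}(C)$. Then $x_+-x_-$ is a linear combination of elements $X^g\rho_i$ with $\bar g\le0$ on $\sigma_0$. Such a $\bar g$ is nonpositive on at least one half, since a segment from $\sigma_+$ to $\sigma_-$ meets $\sigma_0$. Hence $x_+-x_-=y_++y_-$ with $y_\pm\in I\cap\TT_{\sigma_\pm}(C')$. The representative $x_+-y_+=x_-+y_-$ lies in $\TT_{\sigma_+}(C')\cap\TT_{\sigma_-}(C')=\TT_\sigma(C')$.
\end{proof}

\subsection{A relation with prescribed leading term}\label{subsec:relation}
Fix the following data:
\begin{itemize}
\item a rational subspace $\LL_0\subset W$, isotropic for $\sum_T d\alpha_T\wedge d\eta_T$;
\item an element $\tau\in\Gamma$ which does not vanish on $\LL_0$;
\item a subgroup $\Gamma_0$ of finite index in $\{\bar g\in\Gamma:\bar g|_{\LL_0}=0\}$.
\end{itemize}
Put $M=X^\tau$ and $\Omega=\{S\in\LL_0:\tau(S)\ge0\}$. Let $\mathbb{A}$ be the noetherian algebra generated by $M^{-1}$ and the $X^g$ with $\bar g\in\Gamma_0$.

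For each orthant $O$, choose a nonzero integral point on each extreme ray of $\Omega\cap O$ on which $\tau>0$. Let $\mathcal{V}$ be the resulting finite set. By \eqref{eq:dual}, the $Z^S$ with $S\in\mathcal{V}$ commute with each other and have weight zero on $\LL_0$. After scaling, we assume that every $\bar g_S$ lies in $\Gamma_0$.

\begin{prop}\label{prop:relation}
There is a finite product $B$ of factors $Z^S-v^{2k}$, with $S\in\mathcal{V}$ and $k\ge0$, such that $B\in M^{-1}\mathbb{A}+I$.
\end{prop}

\begin{proof}
For $a\ge0$, let
\[
B_a=\prod_{S\in\mathcal{V}}\ \prod_{0\le k<a\tau(S)}(Z^S-v^{2k}).
\]
Let $\sigma$ be the intersection of $\Omega$ with a chamber, and let $O$ be the orthant of that chamber. Apply Lemma \ref{lem:resonance} successively to the points of $\mathcal{V}\cap O$, and multiply on the left by the remaining factors of $B_a$. This gives $M^aB_a\equiv x_a$, where $x_a$ has nonpositive weight on every extreme ray of $\Omega\cap O$, including those with $\tau=0$. The other extreme rays of the pointed cone $\sigma$ are not admissible. Thus $x_aG^b\in\TT_\sigma(0)$ for large $b$, with $G$ as in Lemma \ref{lem:sector}. Since $x_aG^b\equiv x_a$, the set $\{M^aB_a\}_{a\geq0}$ is $\sigma$-bounded.

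Removing the hyperplanes $\bar\theta_{T,\square}=0$ one at a time, Lemma \ref{lem:patch} shows that this set is $\Omega$-bounded. Now $\TT_\Omega(C)$ is a finitely generated left $\mathbb{A}$-module. Indeed, adding a nonnegative integer multiple of $\tau$ to any of its exponents makes the restriction to $\LL_0$ uniformly bounded, and this leaves finitely many cosets of $\Gamma_0$.

The $\mathbb{A}$-submodule of $\TT/I$ generated by the $M^aB_a$ is therefore finitely generated. For some $a$ we get $M^aB_a\in\sum_{a'<a}\mathbb{A}M^{a'}B_{a'}+I$. Multiply on the left by $M^{-a}$. Since $M$ normalizes $\mathbb{A}$ and $B_{a'}\in\mathbb{A}$, we can take $B=B_a$.
\end{proof}

\section{Splitting of the state sum into ideal tetrahedra}

\subsection{The state sum}\label{subsec:statesum}
Present $L$ as the closure of an upward braid with at least two strands. After inserting words $\sigma_i^2\sigma_i^{-2}$, every generator occurs and every component has both an overpass and an underpass. An \emph{arc} joins two consecutive crossings. Write $n_j$ for the color of $K_j$ and $\mathrm{wr}_j$ for its self-writhe.

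With $h=(n-1)/2$, the module $V_n$ has a basis $e_a$, $a=-h,\dots,h$, on which $He_a=2ae_a$, $Ee_a=[h-a]e_{a+1}$ and $Fe_a=[h+a]e_{a-1}$. We use the universal $R$-matrix \cite[XVII.4]{Kas}
\[
R=v^{H\otimes H/2}\sum_{k\ge0}v^{k(k-1)/2}\frac{\{1\}^k}{[k]!}E^k\otimes F^k .
\]
A state labels each arc by a basis index. At a crossing of sign $\epsilon$, the over-strand has color $n_o$ and its label changes from $a$ to $a'=a+k$. The under-strand has color $n_u$ and its label changes from $b$ to $b'=b-k$. Here $k\ge0$, and the matrix entry is
\[
\epsilon^k\,v^{\epsilon(ab+a'b'+k(k-1)/2)+a'b'-ab}\,
\frac{\{h_o-a\}!\,\{h_u+b\}!}{\{h_o-a'\}!\,\{h_u+b'\}!\,\{k\}!}.
\]
The terms $a'b'-ab=\frac12(a^2+b^2-a'^2-b'^2)$ sum to zero over the diagram.

Since $a+b=a'+b'$, there are numbers $r_\rho$ on the regions, unique up to a common constant, such that each label is the number on its right minus the number on its left. Put $u=(n_0,\dots,n_\ell,r)$. Including the quantum trace and the framing correction, the total exponent of $v$ is
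\[
Q(u)=\sum_{\text{crossings}}\epsilon\Bigl(ab+a'b'+\frac{k(k-1)}2\Bigr)+2(r_{\mathrm{right}}-r_{\mathrm{left}})-\sum_j\mathrm{wr}_j\frac{n_j^2-1}{2},
\]
where right and left refer to the two regions meeting the braid axis.

We attach five tetrahedra to each crossing: a central one, and one for each half-arc (over or under, incoming or outgoing). Put
\begin{equation}\label{eq:alpha}
\alpha_{oi}=a-\tfrac{n_o}2,\quad\alpha_{oo}=\tfrac{n_o}2-a',\quad\alpha_{ui}=-\tfrac{n_u}2-b,\quad\alpha_{uo}=\tfrac{n_u}2+b',\quad\alpha_c=k+\tfrac12 .
\end{equation}
This defines an affine map $u\mapsto\alpha(u)$. The denominator factorials are $\{\alpha_T-\frac12\}!$ for $T=oo,uo,c$. The numerator factorials are $\{-\alpha_T-\frac12\}!$ for $T=oi,ui$.

\subsection{The triangulation}
These tetrahedra form the standard five-term triangulation of $S^3\setminus(L\cup\{\pm\infty\})$; see \cite[\S3]{Cho} and \cite[\S2]{DG}. At each crossing there is an octahedron with one apex on each strand and one equatorial vertex in the direction of each half-arc. The equatorial vertices of the over-strand are pulled to $-\infty$, and those of the under-strand to $+\infty$. The central tetrahedron is spanned by the equatorial vertices. The tetrahedron of a half-arc is spanned by its apex, its own equatorial vertex and the two neighboring ones. The two tetrahedra of an arc are glued along their left faces and along their right faces.

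Give type $0$ to the two equatorial diagonals and the edges opposite to them. The equatorial edge at a corner of a region $\rho$ lies in three tetrahedra. In such a tetrahedron $T$, give it type $-$ if that corner contributes $+1$ to $\partial\alpha_T/\partial r_\rho$, and type $+$ if it contributes $-1$. The edges of the triangulation are the following.
\begin{itemize}
\item Each crossing has two \emph{diagonals}, lying in $oi,oo,c$ and in $ui,uo,c$.
\item Each region has a \emph{region edge}, made of the equatorial edges at its corners. Let $e_\infty$ be the edge of the left region.
\item Each stretch of $L$ between consecutive underpasses has an \emph{upper edge} running to $+\infty$. It has type $0$ in the initial $uo$ and the final $ui$. It occurs once with each of the types $+,-$ in every $oi$ and $oo$ along the stretch.
\item \emph{Lower edges} are described likewise, with over and under exchanged.
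\end{itemize}

Every face pairing transposes two of the three types on the face. Within a crossing, and along an arc with two over ends or two under ends, it fixes type $0$ and exchanges $+$ and $-$. Along any other arc, it preserves the type of the region edge and exchanges the other two. Thus the cyclic orders $(0,+,-)$ agree with an orientation of the manifold.

Each half-arc tetrahedron gives one triangle of a cusp torus. The \emph{holonomy} of a normal curve in this torus is the sum of the angles it cuts off on its left, minus those on its right. The two triangles of an arc running from an overpass to an underpass of $K_j$ form an annulus, whose core is a meridian $\mu_j$. A longitude $\lambda$ of $K_0$ runs through the left faces. In each tetrahedron, it cuts off the edge opposite to the right region edge. With suitable orientations,
\begin{align}
\hol(\mu_j)&=\theta_{ui,0}-\theta_{oo,0}=2(\alpha_{oo}-\alpha_{ui}),\label{eq:mu}\\
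\hol(\lambda)&=\sum_{\text{overpasses of }K_0}(\theta_{oi,-}+\theta_{oo,+})-\sum_{\text{underpasses of }K_0}(\theta_{ui,+}+\theta_{uo,-}).\label{eq:lambda}
\end{align}

\subsection{The edge equations}
The \emph{edge equations} on $W$ require the angle sum to be $-2$ at $e_\infty$ and $2$ at every other edge.

\begin{prop}\label{prop:edge}
The edge equations hold if and only if $\alpha=\alpha(u)$ for a unique real $u$, and
\begin{equation}\label{eq:stationary}
\eta\cdot\frac{\partial\alpha}{\partial r_\rho}=\frac{\partial Q}{\partial r_\rho}(u)\qquad\text{for all regions }\rho.
\end{equation}
In that case $\hol(\mu_j)=2n_j$ and $\hol(\lambda)=-2\eta\cdot\partial\alpha/\partial n_0$.
\end{prop}

\begin{proof}
The diagonal equations say that $\alpha_{oi}+\alpha_{oo}+\alpha_c=\alpha_{ui}+\alpha_{uo}+\alpha_c=\frac12$. The equation of an upper edge says that
\[
\alpha_{uo}-\sum(\alpha_{oi}+\alpha_{oo})+\alpha_{ui}=0,
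\]
and the lower edges are similar. All of these follow from \eqref{eq:alpha} by telescoping.

Conversely, assume these equations. The two $\alpha$'s of an arc with two over ends or two under ends sum to zero. On the other arcs, the outgoing $\alpha$ minus the incoming $\alpha$ is then constant along each component. Call this constant $n_j$. Now \eqref{eq:alpha} defines labels which agree on the two halves of each arc, and the diagonal equations give $a'-a=b-b'=k$. This determines $u$.

It remains to treat the regions. Let $r_N,r_E,r_S,r_W$ be the region variables at a crossing. The tuple $(r_S-r_W,\,r_E-r_S,\,r_N-r_W,\,r_E-r_N)$ equals $(a,b,b',a')$ if $\epsilon=1$, and $(b,a,a',b')$ if $\epsilon=-1$. Let $\beta$ be the sum of the three $\alpha$'s at a corner, with the color terms omitted. For either sign, differentiating the term of $Q$ belonging to this crossing gives
\[
\begin{array}{c|c|c}
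\text{corner between}&\beta&\text{derivative}\\\hline
oi,\ ui\ \text{(south)}&a-b+k+\frac12&1-\beta\\
oo,\ uo\ \text{(north)}&b'-a'+k+\frac12&1-\beta\\
oi,\ uo&a+b+\frac12&-\beta\\
ui,\ oo&-a-b+\frac12&-\beta
\end{array}
\]
The omitted color terms cancel around a region, as each arc contributes $n/2$ and $-n/2$. The left and right regions have no north or south corner, and every other region has one of each. Hence $\partial Q/\partial r_\rho=c_\rho-\sum\alpha_T$, summed around the region edge, where $c_\rho=-2$ for the left region and $c_\rho=2$ otherwise. By the choice of types, the angle sum is $\sum\alpha_T+\eta\cdot\partial\alpha/\partial r_\rho$. It equals $c_\rho$ exactly when \eqref{eq:stationary} holds.

The holonomies follow from \eqref{eq:mu} and \eqref{eq:lambda}. In the latter, the $\alpha$-terms telescope to zero along $K_0$.
\end{proof}

\begin{defn}
Let $\LL(\bm)\subset W$ be the affine subspace given by the edge equations together with
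\[
\hol(\mu_j)=2m_j\quad(j\ge1),\qquad\hol(\lambda)=\mathrm{wr}_0\hol(\mu_0).
\]
Let $\LL_0$ be its direction, which does not depend on $\bm$, and put $\tau=\hol(\mu_0)\in\Gamma$.
\end{defn}

By Proposition \ref{prop:edge}, $\LL(\bm)$ consists of the points $(\alpha(u),\eta)$ with $n_j=m_j$ for $j\geq1$ and
\begin{equation}\label{eq:lagr}
\eta\cdot\bar\alpha(\delta)=dQ_u(\delta)\qquad\text{for every direction $\delta$ in the variables }(n_0,r).
\end{equation}
Since $\bar\alpha$ is injective, there is such a point over every $(n_0,r)$. Since the Hessian of $Q$ is symmetric, $\LL_0$ is isotropic. This is an instance of the symplectic property of Neumann and Zagier \cite{NZ}.

\subsection{Spun-normal surfaces}
At an admissible point, the three numbers $\bar\theta_{T,\square}$ are the cyclic differences of the quadrilateral coordinates. The linear parts of the edge equations are therefore the $Q$-matching equations. We use two standard facts.
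\begin{enumerate}
\item[(F1)] \cite[\S\S1--3]{Til} An admissible integral solution of the $Q$-matching equations is realized by an embedded spun-normal surface with finitely many components, none of them vertex linking. It has no ends at $\pm\infty$. On a cusp torus, the linear part of the holonomy is $d$ times a primitive cohomology class, where $d$ is the number of ends there. The ends are annuli made of normal triangles, spiraling about the slope killed by this class.
\item[(F2)] If real angles on a triangulated torus sum to $1$ in each triangle and to $2$ at each vertex, the holonomy of essential simple normal curves is given by a homomorphism on $H_1$; see \cite{FG}. (The difference of two such assignments gives a cocycle, and turning angles give one assignment with zero holonomy.)
\end{enumerate}
We truncate the ends and regard these surfaces as properly embedded in the exterior of $L$. Let $\Omega$ and $\mathcal{V}$ be as in \ref{subsec:relation}. For $S\in\mathcal{V}$, the function $g_S$ is constant on $\LL(\bm)$. Denote its value by $\kappa_S(\bm)$.

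\begin{prop}\label{prop:euler}
For each $S\in\mathcal{V}$ there is a connected surface $\Sigma$ whose boundary consists of essential curves on the torus of $K_0$, meeting a meridian $s\ge1$ times in total, and of $p_j$ meridians of $K_j$ for $j\ge1$. There are integers $e_j$, with $|e_j|\le p_j$, such that for all $\bm$
\[
\frac{\kappa_S(\bm)}{\tau(S)}=\frac1s\Bigl(\chi(\Sigma)-2|\Sigma\cap e_\infty|+\sum_je_jm_j\Bigr).
\]
\end{prop}

\begin{proof}
Realize $S$ using (F1). Both the linear holonomy and the number of ends are additive over components. So on each cusp, the holonomy of a component is a nonnegative multiple of that of $S$. Every component thus lies in $\Omega$ and in the orthant of $S$. By extremality it lies on the ray of $S$. Let $\Sigma$ be one component. The left side of the formula is invariant under scaling, so we may assume that $S$ corresponds to $\Sigma$. By (F1), its boundary is as stated, with $s=\tau(S)$.

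Choose a point of $\LL(\bm)$ with $n_0=0$, and use its angles on the corners of the normal discs. Truncate $\Sigma$ along lifts of simple normal curves in the cusp tori. For an interior vertex $z$, let $\theta(z)$ be its angle sum. For a cell $P$, let $\theta(P)$ be the sum of its angles at interior vertices and $e(P)$ the number of its sides not in $\partial\Sigma$. Boundary vertices and boundary edges cancel in the count, so
\[
\chi(\Sigma)=\sum_z\Bigl(1-\frac{\theta(z)}2\Bigr)+\sum_P\Bigl(1-\frac{e(P)}2+\frac{\theta(P)}2\Bigr).
\]
The first sum is $2|\Sigma\cap e_\infty|$. A whole triangle contributes $0$ to the second. A quadrilateral of type $\square$ contributes $-\theta_\square$, and these terms add up to $\kappa_S(\bm)$. A truncated triangle contributes $\pm\theta/2$ for each boundary arc, where $\theta$ is the angle cut off, with sign $+$ if $\Sigma$ lies on the side of that corner. Hence each boundary curve $\gamma$ contributes $\pm\hol(\gamma)/2$.

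We have $\hol(\mu_0)=\hol(\lambda)=0$. By (F2), the contribution of $\gamma$ is $0$ on $K_0$ and $\pm m_j$ on $K_j$, with a sign independent of $\bm$. This gives the formula.
\end{proof}

\section{Spanning discs}

\subsection{Summation over states}
Fix $\bm$. Let $\mathcal{U}$ be the set of $u$ with $n_0$ an odd integer, $n_j=m_j$ for $j\geq1$, and the labels on each $K_j$ in $\mathbb{Z}+(n_j-1)/2$. It is a coset of the lattice $\Lambda$ of directions with $n_0$ even and $r$ integral. The map $\alpha$ sends $\mathcal{U}$ into $(\mathbb{Z}+\frac12)^N$.

The numerator factorials have poles at negative arguments, so we introduce a variable $\xi$. Let $\iota_T=1$ for $T=oi,ui$, and $\iota_T=0$ otherwise. The algebra $\TT$ acts on functions $\Phi\colon(\mathbb{Z}+\frac12)^N\to\Bbbk(\xi)$ by
\[
(X^{c+x\cdot\alpha+y\cdot\eta}\Phi)(\alpha)=\xi^{x\cdot\iota}\,v^{c+x\cdot(\alpha-y/2)}\,\Phi(\alpha-y).
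\]
Define $\varphi_T$ by the recursion
\[
\varphi_T(\alpha-1)=\bigl(\xi^{\iota_T}v^{\alpha-1/2}-\xi^{-\iota_T}v^{1/2-\alpha}\bigr)\varphi_T(\alpha),
\]
with $\varphi_T(\frac12)=1$ if $\iota_T=0$, and $\varphi_T(-\frac12)=1$ if $\iota_T=1$. Each lagrangian relation is a form of this recursion. Hence $I$ annihilates $\Phi_0=\prod_T\varphi_T(\alpha_T)$.

If $\iota_T=0$, then $\varphi_T(\alpha)$ is $1/\{\alpha-\frac12\}!$ for $\alpha>0$ and is zero for $\alpha<0$. If $\iota_T=1$ and $i\geq0$, then $\varphi_T(-i-\frac12)$ is a Laurent polynomial in $\xi$, equal to $(-1)^i\{i\}!$ at $\xi=1$. Let $\varepsilon(u)$ be the product of these signs $(-1)^i$ and the signs $\epsilon^k$ of the crossings. It is $-1$ raised to an integer-valued affine function on $\mathcal{U}$.

Call $\Phi$ \emph{summable} if its values on $\alpha(\mathcal{U})$ lie in $\Bbbk[\xi^{\pm1}]$ and, for each $n_0$, vanish for all but finitely many $r$. For odd $n$, define
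\[
\langle\Phi\rangle(n)=\sum_{u\in\mathcal{U},\ n_0=n}\varepsilon(u)\,v^{Q(u)}\,\Phi(\alpha(u))\big|_{\xi=1}.
\]

\begin{lem}
The function $\Phi_0$ is summable, and $\langle\Phi_0\rangle(n)=J_L(n,\bm)$ for odd $n\ge1$.
\end{lem}

\begin{proof}
If $\Phi_0(\alpha(u))\ne0$, then $k\ge0$, $a'\le h_o$ and $b'\ge-h_u$ at every crossing. Along a component, the label is at most $h$ just after an overpass, and it cannot increase at an underpass. Each component has an overpass, so all its labels are at most $h$. Likewise they are at least $-h$. Thus $u$ is a state in the sense of \ref{subsec:statesum}. The numerator factorials have nonnegative arguments, and we recover the state sum.
\end{proof}

If $\bar g=x\cdot\alpha+y\cdot\eta\in\Gamma$ vanishes on $\LL_0$, then \eqref{eq:lagr} shows that $y=-\bar\alpha(\delta)$ for a unique $\delta\in\Lambda\otimes\mathbb{Q}$. Let $\Gamma_0$ be the finite index subgroup on which $\delta\in\Lambda$. It does not depend on $\bm$.

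\begin{lem}\label{lem:sum}
Let $\Phi$ be summable and $\bar g\in\Gamma_0$. Then $M^{-1}\Phi$ and $X^g\Phi$ are summable, and
\[
\langle M^{-1}\Phi\rangle(n)=v^{-2n}\langle\Phi\rangle(n),\qquad
\langle X^g\Phi\rangle(n)=\pm v^{g(\LL(\bm))}\langle\Phi\rangle\bigl(n+n_0(\delta)\bigr),
\]
with a sign independent of $n$. In particular, for $S\in\mathcal{V}$,
\[
\langle Z^S\Phi\rangle(n)=\pm v^{\kappa_S(\bm)}\langle\Phi\rangle\bigl(n-\tau(S)\bigr).
\]
\end{lem}

\begin{proof}
The first formula holds because $\tau=2n_0$. For the second, evaluate $g$ at a point of $\LL(\bm)$ over $u+\delta/2$. By \eqref{eq:lagr}, and since $Q$ is quadratic,
\[
g(\LL(\bm))=c+x\cdot\bigl(\alpha(u)-y/2\bigr)-\bigl(Q(u+\delta)-Q(u)\bigr).
\]
Therefore $v^{Q(u)}(X^g\Phi)(\alpha(u))=\xi^{x\cdot\iota}v^{g(\LL(\bm))}v^{Q(u+\delta)}\Phi(\alpha(u+\delta))$. The ratio $\varepsilon(u+\delta)/\varepsilon(u)$ is constant, so we can sum over $r$. For $g=g_S$, equation \eqref{eq:dual} gives $y=2\alpha(S)$, so $n_0(\delta)=-2n_0(S)=-\tau(S)$.
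\end{proof}

\subsection{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $B$ be given by Proposition \ref{prop:relation}. It does not depend on $\bm$, and $B\Phi_0\in M^{-1}\mathbb{A}\Phi_0$.

Suppose that $\deg_L(\bm)=d$, so that $\langle\Phi_0\rangle(n)=F(v^n)$, where $F$ has highest power $t^{d+1}$. By Lemma \ref{lem:sum}, the relation gives an identity for all large odd $n$, and thus an identity of Laurent polynomials in $t=v^n$. Elements of $\mathbb{A}$ do not raise the degree in $t$, and $M^{-1}$ lowers it. So $B$ kills the monomial $t^{d+1}$. The factor $Z^S-v^{2k}$ multiplies this monomial by $\pm v^{\kappa_S(\bm)-(d+1)\tau(S)}-v^{2k}$. For each $\bm$ in the given large set, one of the finitely many factors therefore satisfies
\[
\kappa_S(\bm)=\tau(S)\Bigl(1+\sum_jw_j(m_j-1)\Bigr)+2k .
\]
Both sides are affine in $\bm$, so for some factor the equation holds identically.

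Take $\Sigma$ from Proposition \ref{prop:euler}. Comparing coefficients and using $k\ge0$, we obtain
\[
e_j=sw_j,\qquad\chi(\Sigma)\ge s\Bigl(1-\sum_jw_j\Bigr).
\]
Cap the meridional boundary curves on $K_1,\dots,K_\ell$ with meridian discs. The result $\hat\Sigma$ is a connected surface with nonempty boundary in the exterior of $K_0$, and
\[
1\ge\chi(\hat\Sigma)=\chi(\Sigma)+\sum_jp_j\ge s+\sum_j(p_j-e_j)\ge s\ge1 .
\]
Hence $\hat\Sigma$ is a disc, $s=1$, and $p_j=e_j=w_j$. Its boundary is a longitude, so it extends to the required disc.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
One direction is Theorem \ref{thm:A}. Conversely, the disc shows that $K_0$ is unknotted and gives the upper bound on the annular degree. At $v^{1/2}=1$, a colored link in the solid torus is a product of characters, so
\begin{equation}\label{eq:classical}
\sum_dc_d(\bm)\,\mathrm{ch}_{d+1}(z)=\prod_j\mathrm{ch}_{m_j}\bigl(z^{\lk(K_0,K_j)}\bigr),
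\end{equation}
where $\mathrm{ch}_m(z)=z^{m-1}+z^{m-3}+\dots+z^{1-m}$. The degree of the right side gives the lower bound.
\end{proof}

\section{Detection of the Whitehead link and the Borromean rings}

\subsection{Colored Jones polynomials of Bing doubles}
Two components of the Borromean rings, viewed in the exterior of the third, form the Bing pattern. Let $C$ be a link with chosen component $C_0$. Write $J_C^f(n,\bm')=v^{f(n^2-1)/2}J_C(n,\bm')$, and extend colors linearly to $\Bbbk[V_2]$. Put
\[
P_i=\prod_{j=0}^{i-1}(V_2-v^{2j+1}-v^{-2j-1}),\qquad S_i=\prod_{j=1}^{i}\bigl(V_2^2-4-\{j\}^2\bigr).
\]
We use three results of Habiro \cite[\S6 and \S14]{Hab}:
\begin{itemize}
\item $V_n=\sum_{i\ge0}\qbin{n+i}{2i+1}P_i$;
\item the Hopf link colored by $(S_i,P_k)$ has nonzero invariant exactly when $i=k$;
\item the Borromean rings colored by $(P_i,P_j,P_k)$ have nonzero invariant exactly when $i=j=k$.
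\end{itemize}
The Hopf pairing is nondegenerate. So the Bing pattern colored by $(P_i,P_j)$ equals $\delta_{ij}b_iS_i$, for scalars $b_i\neq0$. Consequently
\begin{equation}\label{eq:bing}
J_{B_f(C)}(n,m,\bm')=\sum_{i=0}^{m-1}b_i\qbin{n+i}{2i+1}\qbin{m+i}{2i+1}J_C^f(S_i,\bm').
\end{equation}
The first binomial is a Laurent polynomial in $v^n$ with highest power $2i+1$. Thus
\begin{equation}\label{eq:bingdeg}
\deg_{B_f(C)}(m,\bm')=2(m-1)\qquad\text{whenever}\quad J_C^f(S_{m-1},\bm')\neq0.
\end{equation}
The $S_i$ span the same space as the $V_n$ with $n$ odd. Since \eqref{eq:bing} is triangular, $J_{B_f(C)}$ determines $J_C^f(n,\bm')$ for all odd $n$.

\begin{lem}\label{lem:nonzero}
If $f\neq0$, then $J_U^f(S_i)$ and $J_H^f(S_i,m')$ are nonzero for all $i$ and $m'$. Also $J_H^0(S_i,m')\ne0$ for $m'>i$.
\end{lem}

\begin{proof}
Let $\psi(n)=v^{f(n^2-1)/2}[nm']$. This is $J_H^f(n,m')$, and it is $J_U^f(n)$ when $m'=1$. Multiplication of the color by $V_2^2-4$ acts as $\Delta\psi(n)=\psi(n+2)-2\psi(n)+\psi(n-2)$. The quantity in question is the value of $\prod_{j=1}^i(\Delta-\{j\}^2)\psi$ at $n=1$.

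If $f=0$, this value is $[m']\prod_{j=1}^i(\{m'\}^2-\{j\}^2)$. If $f\ne0$, set $v=e^\hbar$ and write $\psi=\sum_k\hbar^k\psi_k(n)$. Each $\psi_k$ is an odd polynomial of degree $2k+1$, with leading coefficient $m'(f/2)^k/k!$. Hence $\Delta^l\psi=O(\hbar^l)$, while $\{j\}^2=O(\hbar^2)$. The coefficient of $\hbar^i$ in our value is therefore
\[
(\Delta^i\psi_i)(1)=4^i(2i+1)!\,m'(f/2)^i/i!\neq0.\qedhere
\]
\end{proof}

\subsection{Recognizing a Bing double}

\begin{lem}\label{lem:clasp}
Let $K_0,K_1$ be components of a link $L'$ with $\lk(K_0,K_1)=0$. Suppose that, for $i=0,1$, the knot $K_i$ bounds a disc $D_i$ whose interior meets $L'$ in exactly two points, both on $K_{1-i}$. Then either $K_1$ is a split unknot, or $L'=B_{f'}(C')$ for some $C'$ and $f'$, with $K_0\cup K_1$ as the doubled component.
\end{lem}

\begin{proof}
Make the discs transverse. Their intersection consists of two arcs and some circles. Suppose first that one arc has both ends on $K_0$. It cuts off a part of $D_0$ which misses the other arc, and hence misses $L'\setminus K_0$. Pushing $K_0$ across this part makes $D_1$ disjoint from $L'\setminus K_1$. So $K_1$ is split.

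Otherwise both arcs are clasps: in each disc they join the punctures to the boundary. Every circle of intersection then bounds, in both discs, a subdisc missing the clasps and the link. We remove the circles by innermost disc surgery.

Join the two punctures of $D_i$ by an arc in $D_i$ otherwise missing the clasps. These two arcs and the two clasps form a knot $C_0'$. Shrinking each $D_i$ within itself isotopes $L'$ so that the discs become thin bands along two overlapping arcs of $C_0'$. We can take the bands to be perpendicular along the clasps. The direction across $D_0$ and the direction normal to $D_1$ fit together to give a normal line field on $C_0'$. The homotopy class of this field determines $K_0\cup K_1$ in a tubular neighborhood of $C_0'$.

If the field is orientable, it is a framing $f'$, and we have the Bing pattern with that framing. Adding a half twist reverses the sign of one clasp and makes the linking number $\pm2$. So the field is orientable.
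\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}

\begin{proof}
Let $L=B_f(C)$ be as in the theorem, and suppose that $J_{L'}=J_L$. Let $K_0,K_1$ be the components of $L'$ corresponding to the doubled component. By \eqref{eq:bingdeg} and Lemma \ref{lem:nonzero}, we have $\deg_{L'}(m,\bm')=2(m-1)$ for a large set of colors. Theorem \ref{thm:A} gives a disc bounded by $K_0$ which meets $K_1$ twice and misses any third component. Formula \eqref{eq:bing} is symmetric in $n$ and $m$, so $K_1$ bounds such a disc as well.

By \eqref{eq:annular} and \eqref{eq:classical}, the function $J_{L'}$ determines $|\lk(K_0,K_1)|$, which is therefore zero. The component $K_1$ is not split, since the annular degree with respect to $K_1$ takes positive values. Lemma \ref{lem:clasp} gives $L'=B_{f'}(C')$. It follows from \eqref{eq:bing} that
\[
J_{C'}^{f'}(n,\bm')=J_C^f(n,\bm')\qquad\text{for all odd }n\text{ and all }\bm'.
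\]
Take $n=3$, and give any other component the color $1$. For a zero-framed knot, $J(3)$ has value $3$ and derivative $0$ at $v=1$. Differentiating there shows that $f'=f$.

If $C=U$, then $J_{C'}(n)=[n]$ for odd $n$. By Theorem \ref{thm:A} with $\ell=0$, the knot $C'$ is trivial.

If $C=H$, then $J_{C'}(n,m')=[nm']$ for odd $n$, so $\deg_{C'}(m')=m'-1$. By Theorem \ref{thm:A}, the first component of $C'$ bounds a disc meeting the second once, so it is a meridian of the second. The second component has invariant $J_{C'}(1,m')=[m']$, and is therefore trivial. Hence $C'$ is the Hopf link.

In both cases $L'=B_f(C)=L$. Finally, the Taylor coefficients of the colored Jones polynomials at $v=1$ are finite type invariants, which gives the last assertion.
\end{proof}

\end{document}
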